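\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Energy quantization for the supercritical semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the energy identity for sequences of suitable weak solutions of
$\partial_tu=\Delta u+|u|^{4/(m-2)}u$ in dimension $n$, where $3\le m<n$ is an integer. The density of the defect measure is almost everywhere a finite sum of energies of $m$-dimensional bubbles. For nonnegative solutions it is an integer multiple of the Aubin--Talenti energy. This solves a problem posed by K.~Wang and J.~Wei. We deduce it from a compactness theorem for the Lane--Emden equation with a forcing term that is only bounded in $L^2$, and this exponent is optimal. The proof combines the Pohozaev identity with an interpolation inequality which turns almost every normal slice into a Palais--Smale sequence.
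\end{abstract}

\maketitle

\section{Introduction}

When a variational problem is invariant under dilations, bounded sequences of solutions may lose energy in the limit, and the first task of a blow-up analysis is to account for this loss. In the critical dimension the loss occurs at points, and one expects it to be the total energy of finitely many entire solutions, the bubbles. Above the critical dimension the loss is spread along a set of positive dimension, and the same statement is expected for its density. This is more delicate, because the restriction of a solution to a normal slice solves the critical equation only up to an error, which contains the second derivatives along the set. Such energy identities were proved by Lin and Rivi\`ere \cite{LR} for stationary harmonic maps into spheres, and by Naber and Valtorta for Yang--Mills fields \cite{NV1} and for harmonic maps into general targets \cite{NV2}.

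In this paper we treat the semilinear heat equation
\begin{equation}\label{heat}
\partial_tu=\Delta u+f(u),\qquad f(u)=|u|^{p-1}u,\qquad p>\frac{n+2}{n-2},
\end{equation}
in $Q=\Omega\times(t_1,t_2)$, where $\Omega\subset\R^n$ is a bounded open set and $n\ge3$. Throughout, we put
\[
\alpha=\frac2{p-1},\qquad m=\frac{2(p+1)}{p-1}=2+2\alpha,\qquad k=n-m>0,\qquad q=\frac{p+1}p .
\]
Thus $p=\frac{m+2}{m-2}$. The energy density, which has no sign, and the stress tensor are
\[
e(u)=\frac{|\nabla u|^2}2-\frac{|u|^{p+1}}{p+1},\qquad T(u)=e(u)I-\nabla u\otimes\nabla u .
\]
Following \cite{WW2}, a distributional solution $u\in H^1(Q)\cap L^{p+1}(Q)$ of \eqref{heat} is called a \emph{suitable weak solution} if
\begin{gather}
\int_QT(u):\nabla X=\int_Q\partial_tu\,\nabla u\cdot X,\label{pstat}\\
\int_Q e(u)\,\partial_t\phi-\phi|\partial_tu|^2-\partial_tu\,\nabla u\cdot\nabla\phi\ \ge0\label{pen}
\end{gather}
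for all $X\in C_c^\infty(Q;\R^n)$ and $0\le\phi\in C_c^\infty(Q)$. Smooth solutions satisfy both conditions. Consider a sequence of suitable weak solutions with
\begin{equation}\label{pbound}
\sup_i\int_Q|\nabla u_i|^2+|u_i|^{p+1}+|\partial_tu_i|^2<\infty .
\end{equation}
After passing to a subsequence, there is a Radon measure $\mu\geq0$, the \emph{defect measure}, such that
\begin{equation}\label{pdefect}
u_i\wto u\ \text{ in }H^1(Q),\qquad |\nabla u_i|^2\,dz\,dt\wto|\nabla u|^2\,dz\,dt+\mu .
\end{equation}

When $m$ is not an integer, K.~Wang and J.~Wei showed that $\mu=0$, first for time-independent solutions \cite{WW1} and then in general \cite{WW2}. The elliptic theory rests on Pacard's monotonicity formula \cite{Pa}. See \cite{FWZ} for the finer structure of singular sets.

When $m$ is an integer, $p$ is the critical exponent of $\R^m$. We then call \emph{bubble} a nonzero solution $W\in\dot H^1(\R^m)$ of $\Delta W+f(W)=0$. By \cite{CGS}, the nonnegative bubbles are the translates and dilates of the Aubin--Talenti function $U$. They all have the same energy
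\[
\Lambda=\int_{\R^m}|\nabla U|^2=\int_{\R^m}U^{p+1}.
\]
Concentration of such bubbles along $k$-dimensional sets does occur, and it produces type II blow-up \cite{DMW,DMWZ}. Wang and Wei \cite{WW2} proved that $\mu=\mu_t\,dt$ with $\mu_t$ $k$-rectifiable, and that the pair $(u,\mu)$ is a generalized Brakke flow. They obtained the quantization of energy in the critical case $m=n$. In \cite[Section 2]{WW2} they list quantization in the general case, the analogue of \cite{LR,NV1}, as an open problem. Our main result solves it.

\begin{thm}\label{main}
Let $m$ be an integer, and let $u_i$ be suitable weak solutions of \eqref{heat} satisfying \eqref{pbound} and \eqref{pdefect}. Then $\mu=\mu_t\,dt$, and for a.e.\ $t$ we have $\mu_t=\theta_t\HH^k\llcorner\Sigma_t$ with $\Sigma_t$ countably $k$-rectifiable. For $\mu_t$-a.e.\ $z$ there are finitely many bubbles $W^1,\dots,W^N$ such that
\[
\theta_t(z)=\sum_{l=1}^N\int_{\R^m}|\nabla W^l|^2 .
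\]
These bubbles are blow-up limits of $u_i(\cdot,t)$ at $z$, in the sense of Theorem \ref{identity} below. If $u_i\ge0$, then $\theta_t(z)=N\Lambda$.
\end{thm}

No assumption is made on the weak limit $u$. When $u$ is not too singular, the defect measure evolves by itself, and we obtain the following.

\begin{thm}\label{brakke}
In Theorem \ref{main}, assume that $u_i\ge0$ and $u\in L^{2p}_{loc}(Q)$, for instance $u=0$. Then $\Lambda^{-1}\mu_t$ is an integral Brakke flow of codimension $m$. That is, for a.e.\ $t$ it is the weight of an integral $k$-varifold with generalized mean curvature $H$, we have $H\in L^2(\mu)$, and
\[
\int_Q\big(\partial_t\phi+H\cdot\nabla\phi-\phi|H|^2\big)\,d\mu_t\,dt\ge0\qquad\text{for all }0\le\phi\in C_c^\infty(Q).
\]
\end{thm}

The new assertion here, compared with \cite{WW2}, is integrality. It is the counterpart in codimension $m\ge3$ of Tonegawa's theorem \cite{To} for the Allen--Cahn equation, and it is a standing hypothesis in Brakke's regularity theory \cite{Br}. We do not address the regularity of the pair $(u,\mu)$ for general $u$, which is a second problem raised in \cite{WW2}.

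To prove Theorem \ref{main}, we freeze the time and regard $\partial_tu_i$ as a forcing term. We call $u\in H^1(\Omega)\cap L^{p+1}(\Omega)$ a \emph{stationary solution with forcing} $g\in L^2(\Omega)$ if
\begin{equation}\label{loc}
\Delta u+f(u)=g,\qquad \dv T(u)=-g\nabla u
\end{equation}
in distributions. If $u\in H^2_{loc}\cap L^{2p}_{loc}$, the second equation follows from the first. We consider sequences of such solutions with
\begin{equation}\label{seq}
\begin{gathered}
\sup_i\int_\Omega|\nabla u_i|^2+|u_i|^{p+1}+g_i^2<\infty,\\
u_i\wto u\ \text{ in }H^1(\Omega),\qquad|\nabla u_i|^2\,dz\wto|\nabla u|^2\,dz+\mu .
\end{gathered}
\end{equation}
The first step extends the alternative of \cite{WW1}, where $g_i=0$, to this setting.

\begin{thm}\label{rect}
Let $(u_i,g_i)$ satisfy \eqref{loc} and \eqref{seq}. Then $|u_i|^{p+1}dz\wto|u|^{p+1}dz+\mu$, and the following holds.
\begin{enumerate}
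\item[(i)] If $m$ is not an integer, then $\mu=0$.
\item[(ii)] If $m$ is an integer, then $\mu=\theta\HH^k\llcorner\Sigma$ with $\Sigma$ countably $k$-rectifiable, and
\[
\nabla u_i\otimes\nabla u_i\,dz\wto\nabla u\otimes\nabla u\,dz+\tfrac1mP^\perp\mu .
\]
Here $P(z)$ is the orthogonal projection onto $T_z\Sigma$, and $P^\perp=I-P$.
\end{enumerate}
\end{thm}

The central step is the computation of $\theta$. To our knowledge it is new even for smooth positive solutions with $g_i=0$.

\begin{thm}\label{identity}
In case (ii) of Theorem \ref{rect}, the following holds for $\mu$-a.e.\ $z_0$. There are bubbles $W^1,\dots,W^N$ on $(T_{z_0}\Sigma)^\perp\cong\R^m$, a subsequence $i_j$, points $z_j^l\to z_0$ and scales $\lambda_j^l\to0$ such that
\[
(\lambda_j^l)^\alpha u_{i_j}(z_j^l+\lambda_j^l\,\cdot)\wto W^l\circ P^\perp(z_0)\quad\text{in }H^1_{loc}(\R^n),
\]
and
\[
\theta(z_0)=\sum_{l=1}^N\int_{\R^m}|\nabla W^l|^2 .
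\]
The bubbles are distinct: for $l\ne l'$ we have $z_j^l-z_j^{l'}\perp T_{z_0}\Sigma$ and
\begin{equation}\label{sep}
\frac{\lambda_j^l}{\lambda_j^{l'}}+\frac{\lambda_j^{l'}}{\lambda_j^l}+\frac{|z_j^l-z_j^{l'}|^2}{\lambda_j^l\lambda_j^{l'}}\to\infty .
\end{equation}
If $u_i\ge0$, then $\theta(z_0)=N\Lambda$.
\end{thm}

Finally, the forcing controls the mean curvature of the limit, as in the theorem of R\"oger and Sch\"atzle \cite{RS} on diffuse hypersurfaces. The same computation shows that $L^2$ is the optimal space for the forcing.

\begin{thm}\label{willmore}
Let $m$ be an integer.
\begin{enumerate}
\item[(i)] In Theorem \ref{rect}, suppose $u\in L^{2p}_{loc}$ and put $g=\Delta u+f(u)$. Then the varifold $(\Sigma,\theta)$ has a generalized mean curvature $H$, and
\[
\int|H|^2d\mu\le m\liminf_{i\to\infty}\int_\Omega|g_i-g|^2 .
\]
\item[(ii)] For every closed embedded smooth $k$-manifold $S\subset\Omega$, equality holds for some sequence $0\le u_i\in C_c^\infty(\Omega)$ with $u=0$ and $\mu=\Lambda\HH^k\llcorner S$.
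\item[(iii)] If the $L^2$ bound on $g_i$ in \eqref{seq} is replaced by the condition that $g_i\to0$ in $L^s$ for all $s<2$, then every finite Radon measure $\mu\geq0$ on $\Omega$ occurs.
\end{enumerate}
\end{thm}

Let us describe the method. With an $L^2$ forcing there is in general no uniform Morrey bound, and small energy does not imply boundedness. We therefore use the Pohozaev identity only at points where the energy dominates the forcing on all scales. This yields a positive upper density for $\mu$, and rectifiability then follows from \cite{ADHR}. Next we blow up at a typical point and choose a good normal slice, as in \cite{Lin,LR}. The main new ingredient is Proposition \ref{interp}. It shows that the second derivatives along $\Sigma$ tend to zero in $L^q$, the dual of the critical Lebesgue space of the slice. The slices are then Palais--Smale sequences, and Struwe's theorem \cite{St} replaces the analysis of neck regions.

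\section{Preliminaries}

In this section we recall the two theorems that we use from the literature and derive two lemmas. We write $M$ for the Hardy--Littlewood maximal operator, and
\[
\Theta^{*s}(\mu,z)=\limsup_{r\to0}r^{-s}\mu(B_r(z)).
\]
Constants $C$ depend only on $n$ and $p$.

When $m$ is an integer, let $J(w)=\int_{\R^m}\frac12|\nabla w|^2-\frac1{p+1}|w|^{p+1}$. Then $J(W)=\frac1m\int|\nabla W|^2$ for every bubble, and $L^q(\R^m)\subset\dot H^{-1}(\R^m)$. We need the following case of Struwe's global compactness theorem. For the separation of the parameters, see also \cite{Ge}.

\begin{thm}[\cite{St}]\label{struwe}
Let $w_j\in H^1(\R^m)$ be supported in the unit ball. Assume that $w_j\to0$ in $L^2$, that $\Delta w_j+f(w_j)\to0$ in $L^q(\R^m)$, and that $J(w_j)\to c$. Then, along a subsequence, there are bubbles $W^1,\dots,W^N$ with $N\geq0$, bounded points $x_j^l$ and scales $\lambda_j^l\to0$, separated as in \eqref{sep}, such that
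\[
(\lambda_j^l)^\alpha w_j(x_j^l+\lambda_j^l\,\cdot)\wto W^l\ \text{ in }\dot H^1(\R^m),\qquad c=\sum_{l=1}^NJ(W^l).
\]
\end{thm}

\begin{thm}[{\cite[Section 3]{ADHR}}]\label{adhr}
Let $\mathbf m$ be an $\R^{n\times n}$-valued Radon measure on an open subset of $\R^n$ whose divergence is a Radon measure. Assume that $d\mathbf m/d|\mathbf m|$ has rank at least $\ell$ at $|\mathbf m|$-a.e.\ point. Then $|\mathbf m|\ll\HH^\ell$, and the restriction of $\mathbf m$ to $\{\Theta^{*\ell}(|\mathbf m|,\cdot)>0\}$ has the form $\lambda\,\HH^\ell\llcorner R$. Here $R$ is countably $\ell$-rectifiable, and the matrix $\lambda(z)$ vanishes on $(T_zR)^\perp$ for $\HH^\ell$-a.e.\ $z\in R$.
\end{thm}

\begin{lm}\label{rank}
Let $\mu\geq0$ be a Radon measure on $\Omega$ with $\Theta^{*k}(\mu,\cdot)>0$ $\mu$-a.e. Let $A$ be a measurable field of symmetric matrices with $A\le I$ and $\tr A=k$. Assume that $\dv(F\,dz+A\mu)$ is a Radon measure for some matrix field $F\in L^1_{loc}$. If $k$ is not an integer, then $\mu=0$. If $k$ is an integer, then $\mu=\theta\HH^k\llcorner\Sigma$ with $\Sigma$ countably $k$-rectifiable, and $A=P$ $\mu$-a.e.
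\end{lm}

\begin{proof}
The measure $\mu$ is carried by $\{\Theta^{*k}(\mu,\cdot)>0\}$, which has $\sigma$-finite $\HH^k$ measure. In particular $\mu$ is singular. For all but countably many $c\in\R$, the matrix $F+cI$ is invertible a.e. Fix such a $c$ and put $\mathbf m=(F+cI)\,dz+A\mu$.

The matrix $A$ has at least $\ell=\lceil k\rceil$ positive eigenvalues, and $|A|\ge k/\sqrt n$. Hence Theorem \ref{adhr} applies, and $\mu\le C|\mathbf m|\ll\HH^\ell$. If $k<\ell$, this forces $\mu=0$. If $k=\ell$, then $\mu$ is carried by $R$, and $A$ vanishes on $(T_zR)^\perp$. On $T_zR$ the matrix $A$ then has $k$ eigenvalues, each at most $1$, with sum $k$. So $A=P$.
\end{proof}

The next lemma is a form of Allard's strong constancy lemma \cite{Al} that requires no sign.

\begin{lm}\label{const}
Let $k$ be an integer. Let $a_j$ be bounded in $L^1(B_1^k)$ and converge in distributions to a constant $a$. Assume that $\nabla a_j=\dv X_j+b_j$, where $X_j\to0$ in $L^1$ and $b_j$ is bounded in $L^1$. Then $a_j\to a$ in measure on $B^k_{1/2}$.
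\end{lm}

\begin{proof}
Take $\zeta\in C_c^\infty(B_1^k)$ equal to $1$ on $B^k_{1/2}$. Then $\nabla(\zeta a_j)=\dv(\zeta X_j)+c_j$, with $c_j$ bounded in $L^1$ and supported in $B_1^k$. We mollify this equation at a scale so small that $\zeta a_j$ changes by $o(1)$ in $L^1$. Thus we may assume that all terms are smooth. If $\Gamma$ is the fundamental solution of $\Delta$ in $\R^k$, then
\[
\zeta a_j=\Delta^{-1}\dv\dv(\zeta X_j)+\nabla\Gamma*c_j .
\]
The first term tends to zero in distributions, and also in measure by the weak $(1,1)$ estimate for singular integrals. The second term is precompact in $L^1_{loc}$. It therefore converges in $L^1_{loc}$ to its distributional limit, which is $\zeta a$.
\end{proof}

\section{The local problem with forcing}

In this section $(u,g)$ is one solution of \eqref{loc}. We derive the Pohozaev identity and then an estimate under a small energy condition. For a ball $B_r=B_r(z_0)\subset\Omega$ we define
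\begin{gather*}
h(r)=r^{-k-2}\int_{B_r}u^2,\qquad G(r)=r^{2-k}\int_{B_r}g^2,\\
D(r)=h(r)+r^{-k}\int_{B_r}\big(|\nabla u|^2+|u|^{p+1}\big),\\
E(r)=r^{-k}\int_{B_r}e(u)+\frac\alpha2r^{-k-1}\int_{\partial B_r}u^2 .
\end{gather*}
We write $D(z_0,r)$ when the center matters. These quantities and \eqref{loc} are invariant under the scaling $(u,g)\mapsto(r^\alpha u(z_0+r\,\cdot),\,r^{\alpha+2}g(z_0+r\,\cdot))$. For $g=0$, the following is the monotonicity formula of \cite{Pa}.

\begin{prop}[Pohozaev identity]
Let $Z=(z-z_0)\cdot\nabla u+\alpha u$. The function $E$ is locally absolutely continuous, and for a.e.\ $r$
\begin{equation}\label{poho}
E'(r)=r^{-k-2}\int_{\partial B_r}Z^2-r^{-k-1}\int_{B_r}gZ\ \ge\ -\frac Cr\sqrt{G(r)D(r)} .
\end{equation}
\end{prop}

\begin{proof}
Let $z_0=0$. We test the two equations in \eqref{loc} with $\phi(|z|)u$ and $\phi(|z|)z$, and let $\phi$ tend to the indicator function of $[0,r]$. For a.e.\ $r$ this gives
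\begin{gather*}
\int_{B_r}\big(|\nabla u|^2-|u|^{p+1}\big)=\int_{\partial B_r}uu_r-\int_{B_r}gu,\\
\int_{B_r}\big(ne-|\nabla u|^2\big)=r\int_{\partial B_r}(e-u_r^2)+\int_{B_r}g\,z\cdot\nabla u .
\end{gather*}
Since $ne-|\nabla u|^2=ke+\alpha(|\nabla u|^2-|u|^{p+1})$, we obtain
\[
r\int_{\partial B_r}e-k\int_{B_r}e=\int_{\partial B_r}(ru_r^2+\alpha uu_r)-\int_{B_r}gZ .
\]
The left side is $r^{k+1}$ times the derivative of the first term of $E$. Since $n-k-2=2\alpha$, the derivative of the second term is $r^{-k-2}\int_{\partial B_r}(\alpha^2u^2+\alpha ruu_r)$. Adding them gives the identity in \eqref{poho}. The inequality follows by Cauchy--Schwarz.
\end{proof}

\begin{lm}\label{prop}
There is $\eps_0=\eps_0(n,p)>0$ with the following property. If $D(1)\le\eps_0$, and $G(r)\le\eps_0r^2D(r)$ for all $r\le1$, then $D(r)\le CD(1)$ for all $r\le1$.
\end{lm}

\begin{proof}
{\bf Step 1.} For $r\le\frac12$ we have
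\begin{equation}\label{cacc}
D(r)\le C\Big(\sup_{r\le\rho\le2r}E(\rho)^++h(2r)+G(2r)\Big).
\end{equation}
Indeed, rescale so that $r=1$. Let $\phi$ be a radial nonincreasing cut-off function, equal to $1$ on $B_1$ and supported in $B_2$. We use
\[
|\nabla u|^2+|u|^{p+1}=2m\,e-(m-1)(|\nabla u|^2-|u|^{p+1}).
\]
Now $\int\phi e=\int_1^2(-\phi'(\rho))\big(\int_{B_\rho}e\big)\,d\rho\le2^k\sup_{[1,2]}E^+$, and
\begin{equation}\label{nehari}
\int\phi\,(|\nabla u|^2-|u|^{p+1})=\frac12\int u^2\Delta\phi-\int\phi gu .
\end{equation}
This proves \eqref{cacc}.

\smallskip\noindent
{\bf Step 2.} There is $C_1=C_1(n,p)$ such that, for every $\vartheta\in(0,\frac14)$ and some $\eps(\vartheta)>0$,
\begin{equation}\label{harm}
D(r)\le\eps(\vartheta),\quad G(r)\le\eps(\vartheta)D(r)\quad\Longrightarrow\quad h(2\vartheta r)\le C_1\vartheta^{2\alpha}D(r).
\end{equation}
Otherwise, after scaling to $r=1$, there are solutions $u_j$ violating the conclusion with $0<D_j(1)\to0$ and $G_j(1)=o(D_j(1))$. The functions $\tilde u_j=D_j(1)^{-1/2}u_j$ have norm at most $1$ in $H^1(B_1)$. As $q<2$,
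\[
\|\Delta\tilde u_j\|_{L^q(B_1)}\le o(1)+D_j(1)^{\frac1q-\frac12}\to0 .
\]
So a subsequence converges in $L^2(B_1)$ to a harmonic function, which is bounded by $C$ on $B_{1/2}$. For this function $h(2\vartheta)\le C\vartheta^{2\alpha}$. This is a contradiction if $C_1$ is large.

\smallskip\noindent
{\bf Step 3.} Put $D^*(r)=\max_{[r,1]}D$. Let $\eps_0\le\min\{1,\eps(\vartheta)\}$, and suppose that $r<\vartheta$ and $D^*(r)\le\eps(\vartheta)$. By averaging, there is $\rho_0\in[\frac12,1]$ with $E(\rho_0)\le CD(1)$. By \eqref{poho} and the hypothesis, $E'\ge-C\sqrt{\eps_0}\,D$. Hence
\[
E(\rho)\le CD(1)+C\sqrt{\eps_0}\,D^*(r)\qquad\text{for }r\le\rho\le2r .
\]
We insert this into \eqref{cacc} and apply \eqref{harm} at the radius $r/\vartheta$. This gives
\[
D(r)\le CD(1)+C\big(\sqrt{\eps_0}+\vartheta^{2\alpha}\big)D^*(r),
\]
with $C$ independent of $\vartheta$. Fix $\vartheta$ so that $C\vartheta^{2\alpha}\le\frac14$, and require $C\sqrt{\eps_0}\le\frac14$. The same bound then holds at all radii in $[r,\vartheta)$, while $D\le\vartheta^{-k-2}D(1)$ on $[\vartheta,1]$. We conclude that, for every $r\le1$,
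\[
D^*(r)\le\eps(\vartheta)\quad\Longrightarrow\quad D^*(r)\le C_2D(1),
\]
where $C_2=C_2(n,p)\geq1$. Finally we require $C_2\eps_0<\eps(\vartheta)$. The lemma follows from the continuity of $D^*$ on $(0,1]$.
\end{proof}

The next estimate takes the place of small energy regularity.

\begin{prop}\label{small}
There is $\eps_1=\eps_1(n,p)\in(0,1)$ such that, if $\delta=D(z_0,2R)\le\eps_1$, then
\[
\int_{B_R\cap\{|u|>CR^{-\alpha}\}}|u|^{p+1}\le C\delta^{\frac{p-1}2}\int_{B_{2R}}|\nabla u|^2+CR^2\int_{B_{2R}}g^2 .
\]
\end{prop}

\begin{proof}
We may assume $R=1$ and $\delta>0$. Call $z\in B_1$ bad if
\[
\eps_0\int_{B_r(z)}|u|^{p+1}<\int_{B_r(z)}g^2\qquad\text{for some }r\le1 .
\]
By the Besicovitch covering theorem, the integral of $|u|^{p+1}$ over the bad set is at most $C\int_{B_2}g^2$.

Let $z\in B_1$ be a Lebesgue point of $u$ which is not bad. We have $D(z,1)\le2^{k+2}\delta$. So, for $\eps_1$ small, Lemma \ref{prop} gives $D(z,r)\le C\delta$ for all $r\le1$. In particular the mean of $|u|$ on $B_r(z)$ is at most $C\sqrt\delta\,r^{-\alpha}$. Put $\Phi=M(1_{B_2}|\nabla u|)$. Summing the Poincar\'e inequality over dyadic balls, we get
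\[
|u(z)|\le Cr\,\Phi(z)+C\sqrt\delta\,r^{-\alpha}\qquad\text{for all }r\le1 .
\]
We optimize in $r$, as in \cite{He}. If $\Phi(z)\le\sqrt\delta$, the choice $r=1$ gives $|u(z)|\le C$. Otherwise we choose $r^{1+\alpha}=\sqrt\delta/\Phi(z)$. Since $1+\alpha=\frac{p+1}{p-1}$, this gives
\[
|u(z)|^{p+1}\le C\delta^{\frac{p-1}2}\Phi(z)^2 .
\]
The proposition follows from the $L^2$ boundedness of $M$.
\end{proof}

\section{Blow-up Behavior}

We now pass to the limit in Proposition \ref{small} and determine the structure of the defect measure.

\medskip\noindent{\bf Proof of Theorem \ref{rect}:}
We have $u_i\to u$ in $L^2_{loc}$ and $f(u_i)\wto f(u)$ in $L^q$. Hence $g_i\wto g=\Delta u+f(u)$ in $L^2$. The identity \eqref{nehari} holds for $u_i$ and for $u$, with any $\phi\in C_c^\infty(\Omega)$, and its right side converges. Therefore
\begin{equation}\label{equi}
|u_i|^{p+1}dz\wto|u|^{p+1}dz+\mu,\qquad e(u_i)\,dz\wto e(u)\,dz+\tfrac1m\mu .
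\end{equation}
The limit asserted in (ii) is determined by $u$ and $\mu$, so we may pass to subsequences. Thus we assume that
\[
g_i^2\,dz\wto\kappa,\qquad\nabla(u_i-u)\otimes\nabla(u_i-u)\,dz\wto\TT\mu,
\]
where $\TT$ is symmetric and nonnegative, with $\tr\TT=1$.

\smallskip\noindent
{\bf Claim.} $\Theta^{*k}(\mu,z_0)>0$ for $\mu$-a.e.\ $z_0$.

\smallskip
Put $\omega=\mu+\kappa+(1+|\nabla u|^2+|u|^{p+1})\,dz$. By the differentiation theorem for Radon measures, for $\mu$-a.e.\ $z_0$ there is $C_0=C_0(z_0)$ such that
\begin{equation}\label{dom}
\omega(\overline B_r(z_0))\le C_0\,\mu(\overline B_r(z_0))\qquad\text{for all small }r .
\end{equation}
Suppose that $\Theta^{*k}(\mu,z_0)=0$ at such a point. H\"older's inequality gives $h(r)\le C\big(r^{-k}\int_{B_r}|u|^{p+1}\big)^{2/(p+1)}$. So by \eqref{equi} and \eqref{dom}, the quantity $\limsup_iD_{u_i}(z_0,2R)$ tends to zero with $R$. Hence Proposition \ref{small} applies to $u_i$ when $R$ is small and $i\geq i(R)$.

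For each fixed $L$, the functions $\min\{|u_i|,L\}^{p+1}$ converge in $L^1_{loc}$. Thus \eqref{equi} implies
\[
\mu(B_R)\le\liminf_{i\to\infty}\int_{B_R\cap\{|u_i|>L\}}|u_i|^{p+1}.
\]
We take $L=CR^{-\alpha}$ and use Proposition \ref{small} and \eqref{dom}. As $R\to0$, we get
\[
\mu(B_R)\le o(1)\,\omega(\overline B_{2R})\le o(1)\,\mu(B_{3R}).
\]
Iteration gives $\mu(B_r)=o(r^n)$. This contradicts \eqref{dom}, since $\omega\ge dz$. The claim is proved.

\smallskip
By \eqref{equi}, $T(u_i)\,dz\wto T(u)\,dz+\frac1mA\mu$ with $A=I-m\TT$. The divergence of this limit is a Radon measure, because $g_i\nabla u_i$ is bounded in $L^1$. Moreover $A\le I$ and $\tr A=n-m=k$. Lemma \ref{rank} now gives (i). In case (ii) it gives rectifiability and $A=P$, that is, $\TT=\frac1mP^\perp$.
\qed

\section{An Interpolation Inequality}

The Calder\'on--Zygmund inequality bounds the Hessian of a solution in $L^q_{loc}$. We show in this section that the second derivative in a given direction is \emph{small} in this norm when the first derivative in that direction is small in $L^2$. Fix
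\[
\sigma=\min\Big\{1,\frac\alpha2\Big\},\qquad\gamma=\frac\sigma{1+\sigma},\qquad\frac1s=\frac{p-\sigma}{p+1}+\frac\sigma2 .
\]
A direct computation gives
\begin{equation}\label{expo}
\frac1s=1-\frac{\alpha-\sigma}m<1,\qquad\frac\gamma2+\frac{1-\gamma}s=\frac1q .
\end{equation}
We allow two different functions in the statement so that it can be localized.

\begin{prop}\label{interp}
Let $w\in H^1(\R^n)$ and $v\in H^1(\R^n)\cap L^{p+1}(\R^n)$, and assume that $b=\Delta w+f(v)\in L^q(\R^n)$. If $\partial$ is the derivative in any unit direction, then
\[
\|\partial^2w\|_{L^q}\le C\|b\|_{L^q}+C\|\partial w\|_{L^2}^\gamma\Big(\int_{\R^n}|\nabla v|^2+|v|^{p+1}\Big)^{\frac1q-\frac\gamma2}.
\]
\end{prop}

\begin{proof}
The Fourier multiplier $K=\partial^2\Delta^{-1}$ is bounded on $L^q$, and
\begin{equation}\label{K}
Kf(v)=Kb-\partial^2w .
\end{equation}
So it suffices to estimate $Kf(v)$. Put
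\[
\Psi=\big(|v|^{p+1}+(M|\nabla v|)^2\big)^{1/s},\qquad\text{so that}\qquad\|\Psi\|_{L^s}^s\le C\int|\nabla v|^2+|v|^{p+1}.
\]
For $z,z'$ outside a null set we have
\[
|v(z)-v(z')|\le C|z-z'|\big(M|\nabla v|(z)+M|\nabla v|(z')\big),
\]
see \cite{Ha}. Also $|f(a)-f(a')|\le p(|a|+|a'|)^{p-\sigma}|a-a'|^\sigma$ for real $a,a'$. Since $|v|\le\Psi^{s/(p+1)}$ and $M|\nabla v|\le\Psi^{s/2}$, the definition of $s$ yields
\begin{equation}\label{holder}
|f(v(z))-f(v(z'))|\le C|z-z'|^\sigma\big(\Psi(z)+\Psi(z')\big).
\end{equation}

Take a Schwartz function $\varphi$ with $\hat\varphi\in C_c^\infty$ and $\hat\varphi=1$ near $0$, and write $\varphi_r=r^{-n}\varphi(\cdot/r)$. Then $\psi=K(\varphi_{1/2}-\varphi)$ is a Schwartz function of mean zero. By \eqref{holder}, for a.e.\ $z$ and all $\rho>0$,
\[
|\psi_\rho*f(v)(z)|=\Big|\int\psi_\rho(z-z')\big(f(v(z'))-f(v(z))\big)\,dz'\Big|\le C\rho^\sigma M\Psi(z).
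\]
At every Lebesgue point of $Kf(v)$ and for every $r>0$, we have
\[
Kf(v)=\varphi_r*Kf(v)+\sum_{j\ge0}\psi_{2^{-j}r}*f(v).
\]
By \eqref{K}, the first term equals $\varphi_r*Kb-(\partial\varphi_r)*\partial w$. Hence, almost everywhere and for all $r>0$,
\[
|Kf(v)|\le CM(Kb)+Cr^{-1}M(\partial w)+Cr^\sigma M\Psi .
\]
Taking the infimum over $r$ at each point, we obtain
\[
|Kf(v)|\le CM(Kb)+C\,M(\partial w)^\gamma(M\Psi)^{1-\gamma}.
\]
We conclude by H\"older's inequality and \eqref{expo}, since $M$ is bounded on $L^q$, $L^2$ and $L^s$.
\end{proof}

\section{Energy Identity}

From now on $m$ is an integer. We first treat concentration on a plane. Write $z=(x,y)\in\R^m\times\R^k$ and $\mathcal C=B_2^m\times B_2^k$.

\begin{prop}\label{flat}
Let $(v_j,g_j)$ solve \eqref{loc} in $\mathcal C$, with $v_j$ bounded in $H^1\cap L^{p+1}$. Assume that $g_j\to0$ and $\nabla_yv_j\to0$ in $L^2(\mathcal C)$. Assume also that $|\nabla v_j|^2dz$ and $|v_j|^{p+1}dz$ both converge to $\theta\HH^k\llcorner\{x=0\}$, where $\theta>0$ is a constant.

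Then there is $y_0\in B^k_{1/2}$ such that, along a subsequence, the following holds. There are bubbles $W^1,\dots,W^N$, points $x_j^l\in B^m_{1/3}$ and scales $\lambda_j^l\to0$, separated as in \eqref{sep}, such that $\theta=\sum_l\int|\nabla W^l|^2$ and
\begin{equation}\label{conv}
(\lambda_j^l)^\alpha v_j(x_j^l+\lambda_j^lx,\,y_0+\lambda_j^ly)\wto W^l(x)\quad\text{in }H^1_{loc}(\R^n).
\end{equation}
\end{prop}

\begin{proof}
By assumption,
\begin{equation}\label{away}
v_j\to0\ \text{ in }H^1\cap L^{p+1}\text{ on compact subsets of }\mathcal C\setminus\{x=0\}.
\end{equation}
Since $q<2<p+1$, H\"older's inequality near $\{x=0\}$ then shows that $v_j\to0$ in $L^2_{loc}(\mathcal C)$ and $\nabla v_j\to0$ in $L^q_{loc}(\mathcal C)$. Fix $\chi\in C_c^\infty(B_1^m)$ with $0\le\chi\le1$ and $\chi=1$ on $B^m_{1/2}$. Put
\[
w_j(x,y)=\chi(x)v_j(x,y)\qquad\text{on }\R^m\times B_1^k .
\]

\noindent{\bf Step 1.} \emph{The equation on the slices.}
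Let $0\le\eta\in C_c^\infty(\mathcal C)$ be equal to $1$ on $B_1^m\times B_1^k$. Then $\eta^{2p}\in C^2$, and
\[
\Delta(\eta^{2p}v_j)+f(\eta^2v_j)=\eta^{2p}g_j+2\nabla\eta^{2p}\cdot\nabla v_j+v_j\Delta\eta^{2p}\to0\quad\text{in }L^q(\R^n).
\]
Moreover $\nabla_y(\eta^{2p}v_j)\to0$ in $L^2$. Proposition \ref{interp}, with $w=\eta^{2p}v_j$ and $v=\eta^2v_j$, gives $\Delta_yv_j\to0$ in $L^q(B_1^m\times B_1^k)$. Now
\[
\Delta_xw_j+f(w_j)=\chi(g_j-\Delta_yv_j)+2\nabla\chi\cdot\nabla_xv_j+v_j\Delta\chi+(\chi^p-\chi)f(v_j).
\]
Together with \eqref{away}, this shows that
\begin{equation}\label{PS}
\Delta_xw_j+f(w_j)\to0\quad\text{in }L^q(\R^m\times B_1^k).
\end{equation}
Note that $v_j\in W^{2,q}_{loc}$, so the left side may be computed on almost every slice.

\smallskip\noindent{\bf Step 2.} \emph{The energy of the slices.}
Let $a_j(y)=\int\chi\,e(v_j)\,dx$. These functions are bounded in $L^1(B_1^k)$ and converge in distributions to $(\frac12-\frac1{p+1})\theta=\theta/m$. We test the second equation in \eqref{loc} with the fields $\chi(x)Y(y)$, where $Y\in C_c^\infty(B_1^k;\R^k)$. This gives $\nabla a_j=\dv X_j+b_j$, with
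\[
X_j=\int\chi\,\nabla_yv_j\otimes\nabla_yv_j\,dx,\qquad b_j=-\int(\nabla\chi\cdot\nabla_xv_j+\chi g_j)\nabla_yv_j\,dx .
\]
Both tend to zero in $L^1(B_1^k)$, so Lemma \ref{const} applies. Furthermore, $J(w_j(\cdot,y))-a_j(y)\to0$ in $L^1(B_1^k)$. Indeed, for $|x|\le\frac12$ the integrands differ by $\frac12|\nabla_yv_j|^2$, and for $|x|\ge\frac12$ we use \eqref{away}. Hence
\begin{equation}\label{level}
J(w_j(\cdot,y))\to\theta/m\quad\text{in measure on }B^k_{1/2}.
\end{equation}

\noindent{\bf Step 3.} \emph{The choice of a slice.}
Define
\[
\beta_j(y)=\|\nabla_yw_j(\cdot,y)\|_{L^2(\R^m)},\qquad\mathcal E_j(y)=\int_{\R^m}\big(|\nabla w_j|^2+|w_j|^{p+1}\big)\,dx
\]
on $B_1^k$, and extend them by zero. Then $M\beta_j\to0$ in $L^2$. By the weak $(1,1)$ inequality and Fatou's lemma, $\liminf_jM\mathcal E_j<\infty$ a.e., and this remains true along any subsequence.

We first pass to a subsequence along which the convergences in (a) and (b) below hold for a.e.\ $y_0$. This is possible by \eqref{away}, \eqref{PS} and \eqref{level}. We then choose $y_0\in B^k_{1/2}$ and a further subsequence such that:
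\begin{enumerate}
\item[(a)] $w_j(\cdot,y_0)$ satisfies the hypotheses of Theorem \ref{struwe} with $c=\theta/m$, and it tends to zero in $L^{p+1}(\{|x|\ge\frac14\})$;
\item[(b)] $M\beta_j(y_0)\to0$;
\item[(c)] $\sup_jM\mathcal E_j(y_0)<\infty$;
\item[(d)] $y_0$ is a Lebesgue point of each map $y\mapsto w_j(\cdot,y)\in L^2(\R^m)$.
\end{enumerate}
Theorem \ref{struwe} provides bubbles $W^l$ and parameters $x_j^l,\lambda_j^l$ with
\[
\theta=m\sum_lJ(W^l)=\sum_l\int_{\R^m}|\nabla W^l|^2 .
\]
Since $W^l\ne0$ and $\lambda_j^l\to0$, (a) implies $\limsup_j|x_j^l|\le\frac14$.

\smallskip\noindent{\bf Step 4.} \emph{Proof of \eqref{conv}.}
Fix $l$ and $L>0$, write $\lambda=\lambda_j^l$, and put
\[
V_j(x,y)=\lambda^\alpha w_j(x_j^l+\lambda x,\,y_0+\lambda y).
\]
On any compact set, $V_j$ is the left side of \eqref{conv} for $j$ large. By scaling,
\[
\int_{\R^m\times B_L^k}|\nabla V_j|^2+|V_j|^{p+1}=\lambda^{-k}\int_{B_{\lambda L}(y_0)}\mathcal E_j\le CL^kM\mathcal E_j(y_0).
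\]
So $V_j$ is bounded in $H^1_{loc}$ by (c). By (d) and the Poincar\'e inequality on dyadic balls, for $r\le\frac12$,
\[
r^{-k}\int_{B_r(y_0)}\|w_j(\cdot,y)-w_j(\cdot,y_0)\|_{L^2(\R^m)}\,dy\le Cr\,M\beta_j(y_0).
\]
We take $r=\lambda L$ and use $\alpha-\frac m2=-1$. By (b),
\[
\int_{B_L^k}\|V_j(\cdot,y)-V_j(\cdot,0)\|_{L^2(\R^m)}\,dy\le CL^{k+1}M\beta_j(y_0)\to0 .
\]
Since $V_j(\cdot,0)\to W^l$ in $L^2_{loc}(\R^m)$, the weak limit of $V_j$ is $W^l(x)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{identity}:}
We may assume that $g_i^2dz\wto\kappa$. The measure $\mu$ is rectifiable and singular with respect to Lebesgue measure. Hence $\mu$-a.e.\ $z_0$ has the following properties as $r\to0$, where $B_r=B_r(z_0)$:
\begin{gather*}
r^{-k}\mu(z_0+r\,\cdot)\wto\theta(z_0)\HH^k\llcorner T_{z_0}\Sigma,\qquad0<\theta(z_0)<\infty,\\
\int_{B_r}|P-P(z_0)|\,d\mu+\int_{B_r}\big(|\nabla u|^2+|u|^{p+1}\big)\,dz=o(r^k),\qquad\kappa(B_r)=O(r^k).
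\end{gather*}
Choose coordinates in which $T_{z_0}\Sigma=\{x=0\}$, and let $r_j\to0$. Put
\[
v_j=r_j^\alpha u_{i_j}(z_0+r_j\,\cdot),
\]
where $i_j\to\infty$ sufficiently fast. By Theorem \ref{rect} and a diagonal argument, $v_j$ is bounded in $H^1\cap L^{p+1}$ on $B_3\supset\mathcal C$, and both energy measures converge to $\theta(z_0)\HH^k\llcorner\{x=0\}$. In addition,
\[
\int_{B_3}|\nabla_yv_j|^2\le Cr_j^{-k}\int_{B_{4r_j}}|P-P(z_0)|\,d\mu+o(1)\to0 .
\]
The square of the $L^2(B_3)$ norm of the forcing of $v_j$ is at most $r_j^{2-k}\kappa(B_{4r_j})+o(1)$, which also tends to zero.

Thus Proposition \ref{flat} applies. It gives the theorem, with the points $z_0+r_j(x_j^l,y_0)$ and the scales $r_j\lambda_j^l$. If $u_i\ge0$, then each $W^l$ is nonnegative and so has energy $\Lambda$.
\qed

\section{Mean Curvature of the Limit}

In this section we estimate the first variation of the limit varifold and construct the examples.

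\medskip\noindent{\bf Proof of Theorem \ref{willmore}:}
(i) Since $\Delta u=g-f(u)\in L^2_{loc}$, we have $u\in H^2_{loc}\cap L^{2p}_{loc}$. Therefore $(u,g)$ satisfies \eqref{loc}. We subtract its second equation from that of $(u_i,g_i)$ and use Theorem \ref{rect}. For $X\in C_c^\infty(\Omega;\R^n)$ we get
\[
\frac1m\int P:\nabla X\,d\mu=\lim_{i\to\infty}\int(g_i-g)\,\nabla(u_i-u)\cdot X .
\]
By Cauchy--Schwarz and Theorem \ref{rect}(ii), the right side is bounded in absolute value by
\[
\liminf_{i\to\infty}\|g_i-g\|_{L^2}\Big(\frac1m\int|X|^2d\mu\Big)^{1/2}.
\]
The Riesz representation theorem in $L^2(\mu)$ gives (i).

(ii) Let $d$ be the distance to $S$, and let $H$ be the mean curvature vector of $S$ at the nearest point. In a tubular neighborhood of $S$,
\[
\Delta d=\frac{m-1}d-H\cdot\nabla d+O(d).
\]
Regard $U$ as a function of the radius, and put $U_\eps(\rho)=\eps^{-\alpha}U(\rho/\eps)$. Let $u_\eps=\chi(d)U_\eps(d)$, where $\chi\geq0$ is a cut-off function with small support, equal to $1$ near $0$. Away from $\rho=0$, both $U_\eps$ and $U_\eps'$ are $O(\eps^\alpha)$. Hence
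\[
g_\eps:=\Delta u_\eps+f(u_\eps)=\chi(d)\,U_\eps'(d)\big(-H\cdot\nabla d+O(d)\big)+O(\eps^\alpha).
\]
Integrating in normal coordinates, we find that $u_\eps\wto0$ in $H^1$, and that $|\nabla u_\eps|^2dz$ and $u_\eps^{p+1}dz$ converge to $\Lambda\HH^k\llcorner S$. The mean of $(H\cdot\xi)^2$ over unit normals $\xi$ is $|H|^2/m$. Therefore $\int g_\eps^2\to\frac\Lambda m\int_S|H|^2$, which proves (ii).

(iii) In this example $g_\eps$ is bounded in $L^2$ and tends to zero a.e. So $g_\eps\to0$ in $L^s$ for every $s<2$. Every finite Radon measure is a weak limit of measures $\Lambda\HH^k\llcorner S_j$ of bounded mass, where $S_j$ is a finite disjoint union of small $k$-spheres. A diagonal sequence proves (iii).
\qed

\section{Energy quantization for the heat equation}

We return to \eqref{heat}. The subsequences to which the local results apply depend on $t$. The point to check is that their defect measures are nevertheless the time slices of $\mu$.

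\medskip\noindent{\bf Proof of Theorem \ref{main}:}
Testing \eqref{heat} with $\phi u_i$ gives
\[
\int_Q\phi\,(|\nabla u_i|^2-|u_i|^{p+1})=\frac12\int_Qu_i^2(\Delta\phi+\partial_t\phi),
\]
and the same identity holds for $u$. Since $u_i\to u$ in $L^2_{loc}(Q)$, we obtain
\begin{equation}\label{pequi}
e(u_i)\,dz\,dt\wto e(u)\,dz\,dt+\tfrac1m\mu .
\end{equation}
After passing to a subsequence, $u_i(\cdot,t)\to u(\cdot,t)$ in $L^2_{loc}(\Omega)$ for a.e.\ $t$. We apply Fubini's theorem to \eqref{heat} and \eqref{pstat}, with a countable dense family of test functions. It follows that, for a.e.\ $t$ and all $i$, the function $u_i(\cdot,t)$ satisfies \eqref{loc} with forcing $\partial_tu_i(\cdot,t)$.

Choose a countable set $\mathcal D\subset C_c^\infty(\Omega)$ such that each nonnegative function in $C_c(\Omega)$ is a uniform limit of squares $\eta^2$, $\eta\in\mathcal D$, with supports in a fixed compact set. For $\eta\in\mathcal D$, put $a_i^\eta(t)=\int\eta^2e(u_i(\cdot,t))\,dz$. By \eqref{pen} and Young's inequality,
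\[
\frac d{dt}a_i^\eta\le\int|\nabla\eta|^2|\nabla u_i|^2\,dz
\]
in distributions. Both $a_i^\eta$ and the right side are bounded in $L^1(t_1,t_2)$. So $a_i^\eta$ is bounded in $BV_{loc}$. Along a further subsequence, $a_i^\eta\to a^\eta$ a.e.\ and in $L^1_{loc}$, for every $\eta\in\mathcal D$.

By Fatou's lemma, the function
\[
L(t)=\liminf_{i\to\infty}\int_{\Omega\times\{t\}}|\nabla u_i|^2+|u_i|^{p+1}+|\partial_tu_i|^2
\]
is integrable. Hence, for a.e.\ $t$, some subsequence of $u_i(\cdot,t)$ satisfies \eqref{seq}, with weak limit $u(\cdot,t)$ and a defect measure $\mu_t$ of mass at most $L(t)$. By \eqref{equi},
\[
a^\eta(t)=\int\eta^2e(u(\cdot,t))\,dz+\frac1m\int\eta^2d\mu_t\qquad\text{for all }\eta\in\mathcal D .
\]
This shows that $\mu_t$ does not depend on the subsequence and is measurable in $t$. We multiply by a test function of $t$, integrate, and compare with \eqref{pequi}. The result is $\mu=\mu_t\,dt$. Theorems \ref{rect} and \ref{identity}, applied to $\mu_t$, complete the proof.
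\qed

\medskip\noindent{\bf Proof of Theorem \ref{brakke}:}
Integrality is contained in Theorem \ref{main}. For the inequality, compare \cite[Section 8]{WW2}; we include the argument.

Since $\Delta u=\partial_tu-f(u)\in L^2_{loc}$, we have $\nabla^2u\in L^2_{loc}$. Multiplying the equation by $X\cdot\nabla u$ and by $\phi\,\partial_tu$, we see that $u$ satisfies \eqref{pstat}, and \eqref{pen} with equality. Put $d_i=u_i-u$. Along a subsequence, as measures on $Q$,
\[
\nabla d_i\otimes\nabla d_i\wto\TT\mu,\qquad|\partial_td_i|^2\wto\nu,\qquad\partial_td_i\,\nabla d_i\wto\xi,
\]
where $\TT\ge0$, $\tr\TT=1$ and $\nu$ is finite. For $0\le\phi\in C_c(Q)$ and continuous vector fields $Y$, Cauchy--Schwarz gives
\begin{equation}\label{CS}
\Big|\int\phi\,Y\cdot d\xi\Big|^2\le\int\phi\,d\nu\int\phi\,\TT(Y,Y)\,d\mu .
\end{equation}
Hence $\xi=-\frac1mH\mu$ for some $H\in L^2(\mu)$. We subtract \eqref{pstat} for $u$ from the limit of \eqref{pstat} for $u_i$, and use \eqref{pequi}. This gives
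\[
\int(I-m\TT):\nabla X\,d\mu=-\int H\cdot X\,d\mu .
\]
The same identity then holds for $\mu_t$, for a.e.\ $t$. By Lemma \ref{rank}, $I-m\TT=P$. So $H(\cdot,t)$ is the generalized mean curvature of $\mu_t$, and $\TT\le\frac1mI$. Now \eqref{CS} yields
\[
\int\phi|H|^2d\mu\le m\int\phi\,d\nu .
\]
Finally, subtracting the energy equality for $u$ from the limit of \eqref{pen}, we get
\[
\frac1m\int\big(\partial_t\phi+H\cdot\nabla\phi\big)\,d\mu\ge\int\phi\,d\nu .
\]
The last two inequalities prove the theorem.
\qed

\end{document}
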